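\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}

\title{Time-periodic oscillations of a single vortex ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
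We construct solutions of the three-dimensional Euler equations made of one vortex ring whose core changes shape periodically in time. We obtain both small oscillations of almost every thin steady ring with uniform core (Case A) and thin rings whose core oscillates with finite amplitude (Case B).
\end{abstract}
\maketitle

{\small Keywords: Euler Equations, Vortex Rings, Periodic Solutions, Complete Resonance, Small Divisors.

2020 AMS subject classification: 76B47, 35Q31, 37K55.}

\section{{\bf Introduction}}

We construct oscillating vortex rings for the incompressible Euler equations
\begin{equation}\label{euler}
v_t+v\cdot\nabla v+\nabla{\sf p}=0,\qquad {\rm div}\,v=0\quad\text{in }\R^3,\qquad v\to0\ \text{ at infinity}.
\end{equation}
The flows are axisymmetric without swirl. In cylindrical coordinates $(r,\phi,z)$ their vorticity is
\begin{equation}\label{patch}
{\rm curl}\,v=r\,{\bf 1}_{S(t)}(r,z)\,e_\phi ,
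\end{equation}
where the core $S(t)$ is bounded by one analytic Jordan curve in $\{r>0\}$. Such a field is a weak solution of \eqref{euler} when $S(t)$ is transported by the flow, see \cite{UY}. We call the ring {\it pulsating}, with minimal period $P>0$, if $S(t)$ is an axial translate of $S(0)$ exactly for $t\in P\Z$. Two regimes will be treated:
\begin{itemize}
\item $A)$ the core is close to the core of a fixed steady ring;
\item $B)$ the core is close to a rotating non-circular shape, and the ring is thin.
\end{itemize}

Thin {\it steady} rings were constructed by Fraenkel \cite{Fr}; see \cite{FB} for the global theory and \cite{CQ} for uniqueness and orbital stability. Their vibrations are a classical subject. Kelvin \cite{Ke} found the linear modes of a straight core, and Dyson \cite{Dy} studied the corresponding modes of a ring. Moore \cite{Mo} described, by formal asymptotics, a ring whose elliptical core oscillates with finite amplitude; see also the survey \cite{SL}. These computations leave open whether a ring can oscillate forever. A perturbed ring may instead shed filaments, as proved for a class of data in \cite{GJZ}.

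The closest result is due to Garc\'{\i}a, Hassainia and Hmidi \cite{GHH}, who constructed time-periodic {\it pairs} of leapfrogging rings (see \cite{DPMW} for finite times). There the oscillation is already present in the reduced dynamics of two circular filaments. For one filament the reduced dynamics is a uniform translation. In the plane, periodic and quasi-periodic patches have been obtained by KAM methods in \cite{BHM}, \cite{HR}, \cite{HHM}. To our knowledge, no pulsating ring with connected core was known.

The main difficulty is that the limit problem is {\it completely resonant}. A very thin core is a disc of unit vorticity. Its boundary particles turn with frequency $1/2$ and its linear modes have frequencies $(j-1)/2$, $j\geq2$. In the plane, rotation invariance allows one to continue each mode to a rigidly rotating patch, called a Kelvin wave \cite{Bu}, \cite{HMV}, \cite{HMW}. The meridian half-plane has no such invariance. The time variable cannot be eliminated, and small divisors appear.

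\subsection{Main results}
For $\eps>0$ and a speed $\bar v$ we use the coordinates $x=x_1+\ii x_2$ given by
\begin{equation}\label{coord}
r^2=1+2\eps x_1,\qquad z=\bar v t-\eps x_2 .
\end{equation}
We seek $Z:\T^2\to\R^2\equiv\mathbb C$, $\T:=\R/2\pi\Z$, such that the boundary particles move according to
\begin{equation}\label{ansatz}
x(t)=Z(t/T,\ \theta+\nu t/T).
\end{equation}
We say that $Z$ is {\it admissible} if it is real analytic and each $Z(\ph,\cdot)$ is a positively oriented embedding. The domain $S_\ph$ bounded by $Z(\ph,\cdot)$ is normalized by
\begin{equation}\label{normal}
|S_\ph|=\pi,\qquad \int_{S_\ph}x_1\,dx=0 .
\end{equation}
Thus all the rings with the same $\eps$ have the same circulation $\Gamma=\pi\eps^2$ and the same impulse. We work in the Banach algebras $X_{\rho,s}=X_{\rho,s}(\T^n)$ with norm
$$
\|f\|_{\rho,s}:=\sum_{k\in\Z^n}|\hat f_k|\,e^{\rho|k|}(1+|k|)^s,\qquad |k|:=|k_1|+\dots+|k_n| .
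$$

Let $Y_\eps(\theta)$ be the boundary of the thin steady ring, see Lemma \ref{steady}. For each $m\geq2$ it has a linear mode $\eta_m(\theta)=e^{\ii m\theta}+O(\eps)$, with frequency $\omega_m(\eps)\to(m-1)/2$ as $\eps\to0$, see Lemma \ref{freq}.

\medskip\noindent
{\bf Theorem A.} {\it There is $\eps_0>0$ with the following property. For almost every $\eps\in(0,\eps_0)$ and every $m\geq2$ there exist $\rho,C>0$ and a set $\mathcal A\subset(0,1)$ with
$$
\lim_{\delta\to0^+}|\mathcal A\cap(0,\delta)|/\delta=1
$$
such that, for every $\delta\in\mathcal A$, equation \eqref{euler} has a pulsating ring of the form \eqref{patch}--\eqref{normal}. Its minimal period is $2\pi T$, the number $\nu$ is irrational, and
$$
\|Z-Y_\eps-\delta W\|_{\rho,0}\leq C\delta^2,\qquad |T-1/\omega_m(\eps)|\leq C\delta .
$$
Here $W$ does not depend on $\delta$, and $\det(W,\partial_\theta Y_\eps)=\re(e^{-\ii\ph}\eta_m)$.}

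\medskip
An $m$-fold Kelvin wave is a planar patch of unit vorticity whose boundary particles move as $e^{\ii\Omega t}K(\theta+\alpha t)$, where $K$ has real Fourier coefficients supported in $1+m\Z$. Lemma \ref{kelvin} gives a branch $(K_\delta,\alpha(\delta),\Omega(\delta))$ of such waves, of area $\pi$, with
$$
K_\delta=e^{\ii\theta}+\delta e^{-\ii(m-1)\theta}+O(\delta^2).
$$
Let $I\ni0$ be any open interval on which the branch continues, analytically in $(\delta,\theta)$, as a family of embedded curves with $\alpha,\Omega>0$. Set
$$
Z_\delta(\ph,\theta):=e^{\ii\ph/m}K_\delta(\theta-\ph/m).
$$

\noindent
{\bf Theorem B.} {\it Let $m\geq3$, let $I_0\subset I$ be a compact interval and let $\varkappa>0$. There exist $\eps_1,\rho,C>0$ and, for every $\eps\in(0,\eps_1)$, a compact set $\mathcal A_\eps\subset I_0$ with $|I_0\setminus\mathcal A_\eps|<\varkappa$, such that for every $\delta\in\mathcal A_\eps$ equation \eqref{euler} has a pulsating ring of the form \eqref{patch}--\eqref{normal}. Its minimal period is $2\pi T$, the number $\nu$ is irrational, and
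$$
\|Z-Z_\delta\|_{\rho,0}+\Big|T-\frac1{m\Omega(\delta)}\Big|\leq C\eps,\qquad
\Big|\bar v-\frac\Gamma{4\pi}\log\frac1\eps\Big|\leq C\Gamma .
$$}

\begin{oss}
In both theorems the boundary stays uniformly analytic for all times, and its particles move quasi-periodically in the frame \eqref{coord}. By Theorem A, almost every thin steady ring has arbitrarily small analytic perturbations, with the same circulation and impulse, which neither form filaments nor converge to a steady ring.
\end{oss}

\begin{oss}
Theorem A includes the elliptical mode $m=2$. Theorem B does not cover elliptical cores of finite amplitude, because $\alpha=\Omega$ for every Kirchhoff ellipse, so that $\nu\equiv1$ is resonant along the whole branch. We make no claim about the excluded parameters, or about stability.
\end{oss}

There are two families of small divisors, $l+\nu j$ and $l+\nu j-\mu\sgn j$, where $\mu$ is proportional to the mean distance of the boundary from the axis. We prescribe both $\nu$ and $\mu$, and compensate by adding artificial flows. Their strengths are set to zero at the end. The linearized operator is conjugated to a diagonal one, up to a remainder which gains more derivatives than the divisors lose. Its invertibility then reduces to injectivity, which we check by computing how the resonances split. They are split by the curvature of the ring in case A), and by the amplitude of the wave in case B).

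Several tools are borrowed. Counterterms go back to Moser \cite{Mos}, and we remove them as in Herman's method \cite{Fe}. The approximate inverse is that of Zehnder \cite{Ze}, built in a moving frame as in \cite{LGJV}. The conjugation is a short version of the descent method of \cite{IPT}. A two-angle ansatz like \eqref{ansatz}, in weighted Fourier algebras, was used for completely resonant wave equations in \cite{BP}.

Section \ref{sec:gen} contains the arguments common to the two cases. Theorems A and B are proved in sections \ref{sec:A} and \ref{sec:B}. Three technical proofs are postponed to the Appendix.

\section{{\bf The contour equation}}\label{sec:gen}

We write $w:=e^{\ii\theta}$, $D:=-\ii\partial_\theta$, $\cH:=\ii\sgn D$ and $\cD:=\partial_\ph+\nu\partial_\theta$. The operators $\cH$, $|D|^{-1}$, $\partial_\theta^{-1}$ vanish on functions independent of $\theta$. The mean over the torus is $\av{\cdot}$. A prime denotes evaluation at a second point $x'$ or $\theta'$, never a derivative. We put $\Sigma:=|w-w'|^2$.

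\subsection{The modified equation}
In the coordinates \eqref{coord} with $\bar v=0$, the axisymmetric Biot--Savart law reads $\dot x=\nabla^\perp\int_SG_0(x,x')\,dx'$, where $\nabla^\perp:=(\partial_2,-\partial_1)$ and
$$
G_0=\frac{\sqrt{rr'}}{2\pi}\,Q_{1/2}\Big(1+\frac{\eps^2q}2\Big),\qquad
q:=\frac1{rr'}\Big[\frac{4(x_1-x_1')^2}{(r+r')^2}+(x_2-x_2')^2\Big].
$$
The Legendre function satisfies $Q_{1/2}(1+t/2)=-\frac12P_0(t)\log t+P_1(t)$, with $P_0,P_1$ analytic near $0$ and $P_0(t)=1+\frac3{16}t+O(t^2)$. Put $A:=\sqrt{rr'}P_0(\eps^2q)$ and $\te:=\eps^2\log(1/\eps)$. Then
\begin{equation}\label{G}
G:=G_0-\frac{\log(1/\eps)+P_1(0)}{2\pi}-\frac{\eps\log(1/\eps)}{4\pi}(x_1+x_1')=-\frac{A\log q}{4\pi}+B,
\end{equation}
with $B=\eps B_1+\te B_2$. The functions $A,B_1,B_2$ are symmetric in $(x,x')$. They are analytic in $(\eps,x,x')$ for $x,x'$ in any fixed disc and $|\eps|$ small. We may therefore regard $\te$ as an independent parameter. For a core of area $\pi$, the terms subtracted in \eqref{G} only produce the uniform axial speed $\te/4$.

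For admissible $Z$ we define $a:=\sqrt{1+2\eps Z_1}$ and
$$
\psi(\ph,x):=\int_{S_\ph}G(x,x')\,dx',\qquad u[Z]:=\nabla^\perp\psi(\ph,Z),\qquad
\cG\eta:=\int_\T G(Z,Z')\,\eta'\,d\theta' .
$$

\begin{lem}\label{analytic}
We have
\begin{equation}\label{kernel}
G(Z,Z')=-\frac1{4\pi}\Big(\frac{a+a'}2+\Sigma A_0\Big)\log\Sigma+B_0 .
\end{equation}
Let $Z_*$ be admissible and $(\eps_*,\te_*)$ small. There exist $\rho_0,\kappa>0$ such that, for $0\le\rho\leq\rho_0$ and $s=1,\dots,20$, the maps
$$
(Z,\eps,\te)\mapsto u[Z]\in X_{\rho,s-1}(\T^2),\qquad (Z,\eps,\te)\mapsto A_0,B_0\in X_{\rho,s-2}(\T^3)\quad(s\geq2)
$$
are analytic and bounded, uniformly in $\rho$, on the ball of radius $\kappa$ around $(Z_*,\eps_*,\te_*)$ in the complexification of $X_{\rho,s}\times\R^2$.
\end{lem}

\begin{proof} See the Appendix. \end{proof}

For $\eps=\te=0$ we have $G=-\frac1{2\pi}\log|x-x'|$. By Green's formula, for a curve $Y(\theta)$,
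\begin{equation}\label{planar}
u[Y]=\cG Y_\theta,\qquad\cG=\tfrac12|D|^{-1}+\cR_Y,\qquad
\cR_Yf:=-\frac1{2\pi}\int_\T\log\Big|\frac{Y-Y'}{w-w'}\Big|f'\,d\theta' .
\end{equation}
For $k\geq1$,
\begin{equation}\label{divided}
\frac{w^k-w'^k}{w-w'}=\sum_{\substack{i+j=k-1\\ i,j\geq0}}w^iw'^j,\qquad
\frac{w^{-k}-w'^{-k}}{w-w'}=-\sum_{\substack{i+j=k+1\\ i,j\geq1}}w^{-i}w'^{-j}.
\end{equation}
Hence, if $Y=w+y$ and $y=\sum y_kw^k$ with $y_k$ real,
\begin{equation}\label{linR}
\cR_YDY=\frac12\sum_{k\leq-1}y_kw^k-\frac12\sum_{k\geq2}y_kw^{2-k}+O(y^2).
\end{equation}

Fix $m\geq2$ and let $\Theta(\ph,x):=\re(e^{-\ii\ph}x^m)$. The unknown is $U=(Z,T,c,\lambda,\chi)$, with $T,c,\lambda,\chi\in\R$. We consider the equation $\cF_0:=(E,N_1,N_2,N_3)=0$, where
\begin{gather*}
E:=\cD Z-\nabla^\perp H(\ph,Z),\qquad H:=T\psi-cx_1-\tfrac\lambda2|x|^2+\chi\Theta,\\
N_1:=\av{|S_\ph|}-\pi,\qquad N_2:=\Big\langle\int_{S_\ph}x_1\,dx\Big\rangle,\qquad N_3:=\tfrac T2\av a-\mu .
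\end{gather*}
The numbers $\lambda,\chi$ are the counterterms. Suppose that $\cF_0=0$, $T>0$, $\lambda=\chi=0$ and $\te=\eps^2\log(1/\eps)$. Then the boundary is transported by a divergence free field, so $|S_\ph|=\pi$. Therefore \eqref{ansatz} describes a solution of \eqref{euler} with
\begin{equation}\label{speed}
\bar v=\te/4+\eps c/T .
\end{equation}
The second condition in \eqref{normal} follows from conservation of the impulse.

We always assume that $Z$ is {\it reversible}: $Z(-\ph,-\theta)=\overline{Z(\ph,\theta)}$. Since $G$ is invariant under the reflection of $x_2,x_2'$, it follows that $E(-\ph,-\theta)=-\overline{E(\ph,\theta)}$. All spaces are restricted accordingly, and scalar components are included in the norms.

To identify the minimal period we use the moment
\begin{equation}\label{moment}
M[Z]:=\Big\langle e^{-\ii\ph}\int_{S_\ph}(x-x_\ph)^m\,dx\Big\rangle ,
\end{equation}
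where $x_\ph$ is the centroid of $S_\ph$. The inner integral is invariant under translations. If $M[Z]\neq0$, its minimal period in $\ph$ is $2\pi$. By uniqueness for the Cauchy problem \cite{UY}, the ring is then pulsating with minimal period $2\pi T$.

\subsection{The linearized operator}
Let $n:=-\ii Z_\theta/|Z_\theta|^2$, so that $\det(n,Z_\theta)=1$. We write a variation of $U$ as $\hat U=(W,\hat T,\hat c,\hat\lambda,\hat\chi)$, with
$$
W=\zeta Z_\theta+\eta n .
$$
Reversibility means that $\zeta$ is odd and $\eta$ is even in $(\ph,\theta)$. The components of $E$ along $Z_\theta$ and $n$ are respectively even and odd. The variations of $N_1$ and $N_2$ are $2\pi\av\eta$ and $2\pi\av{Z_1\eta}$.

\begin{lem}\label{triang}
Let $\cL:=\cD-T\partial_\theta\cG$ and $\hat H:=\hat T\psi-\hat cx_1-\frac12\hat\lambda|x|^2+\hat\chi\Theta$. Then
\begin{align}
\partial_ZE[\zeta Z_\theta]&=(\cD\zeta)Z_\theta+\zeta E_\theta,\label{tan}\\
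\det(\partial_UE[\hat U],Z_\theta)&=\cL\eta-\partial_\theta\big(\hat H(\ph,Z)\big)+\det(E_\theta,W).\label{nor}
\end{align}
\end{lem}

\begin{proof}
Formula \eqref{tan} holds because a change of parametrization does not change $H$. Let $h:=\nabla^\perp H(\ph,Z)$, so that $\det(h,Z_\theta)=\partial_\theta(H(\ph,Z))$. The variation of $H(\ph,Z)$ is $\det(h,W)+T\cG\eta+\hat H$. Hence the variation $\hat h$ of $h$ satisfies
$$
\det(\hat h,Z_\theta)=\det(h_\theta,W)+\partial_\theta(T\cG\eta+\hat H).
$$
Subtracting this from $\det(\cD W,Z_\theta)=\cD\eta+\det(\cD Z_\theta,W)$ gives \eqref{nor}.
\end{proof}

From now on $(\nu,\mu,\eps,\te)$ are analytic functions of a finite dimensional parameter $p$. For $\gamma>0$ let
\begin{equation}\label{cantor}
\cP_\gamma:=\Big\{p:\ |l+\nu j|\geq\frac\gamma{j^{3/2}},\ \ |l+\nu j-\mu|\geq\frac\gamma{j^{3/2}}\quad\forall\, l\in\Z,\ j\geq1\Big\}.
\end{equation}
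Put $L_0:=\cD-\mu\cH$. For $p\in\cP_\gamma$ we define $\cD^{-1}$ and $L_0^{-1}$ by their symbols, and as zero on the constants. The symbols of
\begin{equation}\label{compact}
(1+|D|)^{-2}\cD^{-1},\qquad(1+|D|)^{-2}L_0^{-1}
\end{equation}
are $O((1+|j|)^{-1/2})$, and tend to zero as $|l|\to\infty$ for each $j$, locally uniformly in $p$. So the operators \eqref{compact} are compact on each $X_{\rho,s}$ and norm continuous in $p\in\cP_\gamma$, uniformly in $\rho$.

Define
$$
b:=\tfrac12Ta,\qquad\beta:=\cD^{-1}b,\qquad
\Phi:=(\cos\beta+\sin\beta\,\cH)\big(1+\tfrac12\beta_\theta\cH\partial_\theta^{-1}\big).
$$
Since $\beta$ is odd, $\Phi$ preserves parity.

\begin{lem}\label{conj}
Let $Z\in X_{\rho,20}$ be as in Lemma \ref{analytic} and let $p\in\cP_\gamma$. Then
$$
\cL\Phi=\Phi L_0+R-N_3\Phi\cH,
$$
where $R(1+|D|)^2$ is bounded on $X_{\rho,8}$ and is norm continuous in $(U,p)$, uniformly in $\rho$.
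\end{lem}

\begin{proof}
Write $\equiv$ for equality modulo operators with the stated property of $R$. Let $f\in X_{\rho,14}$. This class of operators is stable under composition, on either side, with $f$, $\cH$ and $\partial_\theta^{-1}$. Moreover
$$
[\cH,f]\equiv0,\qquad[\partial_\theta^{-1},f]\equiv0,\qquad\partial_\theta^{-2}\equiv0,\qquad\cH^2\equiv-1 .
$$
Indeed, the symbols of $\cH$ and $\partial_\theta^{-1}$ change between $j$ and $k$ by at most $C(1+|j-k|)^2(1+|j|)^{-2}$.

Convolution with $-\frac1{4\pi}\log\Sigma$ is $\frac12|D|^{-1}=\frac12\cH\partial_\theta^{-1}$. Since $\Sigma=2-2\cos(\theta-\theta')$, convolution with $-\frac1{4\pi}\Sigma\log\Sigma$ has symbol
\begin{equation}\label{symbol3}
-\frac1{|j|(j^2-1)}\qquad(|j|\geq2).
\end{equation}
Expanding $A_0,B_0$ in \eqref{kernel} in Fourier series, we obtain
$$
T\partial_\theta\cG\equiv\tfrac12\partial_\theta\big(b|D|^{-1}+|D|^{-1}b\big)\equiv b\cH+\tfrac12b_\theta\cH\partial_\theta^{-1}.
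$$
The commutator $[\cD,\Phi]$ is computed by differentiating the coefficients of $\Phi$. As $\cD\beta=b-\av b$,
$$
[\cD,\Phi]\equiv\big((b-\av b)\cH+\tfrac12b_\theta\cH\partial_\theta^{-1}\big)\Phi .
$$
Thus $\cL\Phi\equiv\Phi(\cD-\av b\cH)$, and $\av b=\mu+N_3$.
\end{proof}

There are four scalar unknowns and three constraints. We add a bounded linear functional $\ell_p$ on $X_{0,0}\times\R^4$, analytic in $p$, and set $\mathcal J:=(\partial_U\cF_0,\ell_p)$.

\begin{lem}\label{inverse}
{\bf (Approximate inverse)} Let $\cF_0(U_*,p_*)=0$, with $Z_*$ admissible and $p_*\in\cP_\gamma$. Assume that at $(U_*,p_*)$

{\bf (i)} $\Phi-1$ has norm at most $1/2$ on $X_{\rho,s}$, for $s\leq9$ and all small $\rho$;

{\bf (ii)} $\mathcal J$ is injective on analytic variations.

\noindent
Then, for every small $\rho_0>0$, there are $\kappa,C>0$ such that, whenever
\begin{equation}\label{ball}
\rho_0/4\leq\rho\leq\rho_0,\qquad\|U-U_*\|_{\rho,20}+|p-p_*|\leq\kappa
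\end{equation}
and $p\in\cP_\gamma$, there is a linear operator $\cS(U,p)$, continuous in $(U,p)$, with
\begin{equation}\label{approx}
\|\cS F\|_{\rho,2}\leq C\|F\|_{\rho,8},\qquad
\|(\mathcal J\cS-1)F\|_{\rho,0}\leq C\|\cF_0\|_{\rho,8}\|F\|_{\rho,8}.
\end{equation}
Where $\cF_0=0$ we also have $\cS\mathcal J=1$ on $X_{\rho,20}$.
\end{lem}

\begin{proof}
Let $\mathcal X_\rho:=X^{\rm odd}_{\rho,8}\times X^{\rm even}_{\rho,4}\times\R^4$. To $(f,g,\tau)\in\mathcal X_\rho$ we associate the variation $\mathcal W(f,g,\tau)\in X_{\rho,2}$ with scalar components $\tau$ and
$$
\zeta=\cD^{-1}g,\qquad\eta=\Phi\tilde\eta,\qquad\tilde\eta:=L_0^{-1}f+\av g\in X_{\rho,6}.
$$
By (i), $\mathcal W$ is injective and its range contains $X_{\rho,20}$. Let $\mathcal Q$ send $(F^nn+F^tZ_\theta,\tau)$ to $(F^n,F^t,\tau)$. By Lemmas \ref{triang} and \ref{conj},
\begin{equation}\label{T}
\mathcal J\mathcal W(f,g,\tau)=\mathcal Q^{-1}\mathcal T(f,g,\tau)+\Big(\zeta E_\theta+\big[\det(E_\theta,n)\eta-N_3\Phi\cH\tilde\eta\big]n,\ 0\Big),
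\end{equation}
where, up to an operator of finite rank,
$$
\mathcal T(f,g,\tau)=\big(\Phi f+RL_0^{-1}f,\ \ g+\det(n,\partial_ZE[\eta n]),\ \ \tau\big).
$$
The operator $RL_0^{-1}$ is compact, by \eqref{compact}. The determinant belongs to $X_{\rho,5}$ by Lemma \ref{analytic}, and this space embeds compactly in $X_{\rho,4}$. So $\mathcal T$ is Fredholm of index zero on $\mathcal X_\rho$. It is norm continuous in $(U,p)$, uniformly in $\rho$.

At $(U_*,p_*)$ the last term of \eqref{T} vanishes. By (ii), $\mathcal T$ is then invertible for $\rho=\rho_0/4$ and $\rho=\rho_0$. These are weighted $\ell^1$ spaces, so H\"older's inequality, applied to the columns of $\mathcal T^{-1}$, gives a uniform bound for all intermediate $\rho$. The bound persists on \eqref{ball} for small $\kappa$. By \eqref{T}, the operator $\cS:=\mathcal W\mathcal T^{-1}\mathcal Q$ has the required properties.
\end{proof}

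\subsection{Removal of the counterterms}
Consider an equation $\cF(U,p)=0$ in the same spaces. We say that a zero $(U_*,p_*)$ is {\it regular} if, for every small $\rho_0$, there are $\kappa,C$ such that on \eqref{ball}:
\begin{itemize}
\item $\cF$ is analytic into $X_{\rho,8}$, with first and second derivatives bounded by $C$, and $\partial_U\cF$ extends to a bounded map $X_{\rho,1}\to X_{\rho,0}$;
\item the conclusion of Lemma \ref{inverse} holds with $\cF,\partial_U\cF$ in place of $\cF_0,\mathcal J$.
\end{itemize}

Let $p=(\xi,\varpi,e)$, with $\xi\in\R$, $\varpi\in\R^k$ and $e$ a vector of small parameters. Let $\Lambda(U,p)\in\R^k$ be an analytic function of $p$ and of the scalar components of $U$.

\begin{pro}\label{persist}
Let $(U_\xi,p_\xi)$, $p_\xi=(\xi,\varpi_\xi,0)$, be a curve of solutions of $\cF=0$, $\Lambda=0$, analytic with values in some $X_{\rho,20}$, $\rho>0$. Assume that at $\xi=\xi_*$

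{\bf (H1)} $p_\xi\in\cP_{2\gamma}$ and the zero of $\cF$ is regular;

{\bf (H2)} every analytic $(\hat U,\hat\varpi)$ in the kernel of $\partial_{(U,\varpi)}(\cF,\Lambda)$ has $\hat\varpi=0$;

{\bf (H3)} $\frac d{d\xi}\nu(p_\xi)\neq0$.

\noindent
Then there exist $\rho,C>0$ and a compact interval $J$ centred at $\xi_*$ with the following property. Let $J_\gamma:=\{\xi\in J:p_\xi\in\cP_{2\gamma}\}$. For small $e$ there are sets $J_{\gamma,e}\subset J_\gamma$, which are the slices of a closed set of pairs $(\xi,e)$, with
\begin{equation}\label{measure}
|J_\gamma\setminus J_{\gamma,e}|\leq C|e|^{1/5}.
\end{equation}
For $\xi\in J_{\gamma,e}$ the system $\cF=0$, $\Lambda=0$ has a solution with $p=(\xi,\varpi,e)\in\cP_\gamma$ and
\begin{equation}\label{close}
\|U-U_\xi\|_{\rho,0}+|\varpi-\varpi_\xi|\leq C|e| .
\end{equation}
\end{pro}

\begin{lem}\label{ae}
Let $\nu,\mu$ be analytic functions on an interval. Assume that $\nu$ is not constant and that no function $l+\nu j-\mu$, $l\in\Z$, $j\geq1$, vanishes identically. Then almost every point satisfies the inequalities in \eqref{cantor} for some $\gamma>0$.
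\end{lem}

Both statements are proved in the Appendix.

\section{{\bf Case A: oscillations of a steady ring}}\label{sec:A}

\subsection{The steady rings and their frequencies}
We include a rigid rotation $\sigma$ in the steady equation:
\begin{equation}\label{st}
\alpha Y_\theta=u[Y]+\ii c_0+\ii\sigma Y,\qquad N_1=N_2=0 .
\end{equation}

\begin{lem}\label{steady}
There is $\rho_1>0$ such that, for small $(\eps,\te,\sigma)$, system \eqref{st} has a unique solution $(Y,\alpha,c_0)$ near $(w,\frac12,0)$ in $X_{\rho_1,20}\times\R^2$. It is analytic in the parameters, and the linearized system is invertible. For $\eps=\te=0$ it is $(w,\frac12+\sigma,0)$.
\end{lem}

\begin{proof}
By Lemma \ref{analytic} the system is analytic from $X_{\rho_1,20}$ to $X_{\rho_1,19}$. Reversible curves have real Fourier coefficients. Divide the first equation by $\ii$ and linearize it at $(w,\frac12,0)$, with zero parameters. By \eqref{planar} and \eqref{linR}, its $k$-th coefficient is
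$$
\tfrac{k-1}2y_k\ \ (k\geq2),\qquad\hat\alpha\ \ (k=1),\qquad\tfrac12y_2-\hat c_0\ \ (k=0),\qquad\tfrac k2y_k+\tfrac12y_{2-k}\ \ (k\leq-1).
$$
The two constraints linearize to $2\pi y_1$ and $\pi(y_0+y_2)$. This is an isomorphism, and the Implicit Function Theorem applies.
\end{proof}

In the rest of this section $\te=\eps^2\log(1/\eps)$. We denote the solution by $Y_{\eps,\sigma}$, and put $Y_\eps:=Y_{\eps,0}$. For $\sigma=0$ and $\nu=T\alpha$ we have
$$
\cL=\partial_\ph+\ii T\cN,\qquad\cN:=D(\alpha-\cG).
$$

\begin{lem}\label{freq}
There is $\eps_0>0$ such that, for $0<\eps<\eps_0$, the spectrum of $\cN$ outside the disc $|\omega|\leq1/10$ consists of real, algebraically simple eigenvalues $\pm\omega_j$, $j\geq2$. They are analytic in $\eps$, and so are the eigenfunctions $\eta_j=w^j+O(\eps)$, which have real Fourier coefficients. As $\eps\to0$, for fixed $j$,
\begin{gather}
\alpha-\tfrac12\av a=\tfrac3{64}\eps^2+o(\eps^2),\label{alpha}\\
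\omega_j=(j-1)\alpha+d_j\eps^2+o(\eps^2),\qquad d_j:=\frac3{64}+\frac{2j+1}{16j(j^2-1)} .\label{omega}
\end{gather}
\end{lem}

\begin{proof}
By Lemma \ref{analytic}, $\cN-\alpha(D-\sgn D)$ has norm $O(\eps)$ on $X_{\rho,0}$, $\rho\leq\rho_1$. The eigenvalues of $\alpha(D-\sgn D)$ lie in $\alpha\Z$, and the nonzero ones are simple. Moreover $\cN$ has a real matrix in the Fourier basis and anticommutes with complex conjugation. The first statements follow from analytic perturbation theory \cite{Ka}.

\smallskip\noindent
{\bf Step 1:} {\sl The core to first order.}
We use the Euclidean coordinate $X:=(r-1)/\eps+\ii x_2$. Then $dx=r\,dX$, $q=|X-X'|^2/(rr')$ and $\dot X=r^{-1}\nabla_X^\perp\psi$. To first order in $\eps$, the kernel $r'G$ equals
$$
-\frac1{2\pi}\Big(1+\frac\eps2X_1+\frac{3\eps}2X_1'\Big)\log|X-X'|+{\rm const}\cdot\eps(X_1+X_1').
$$
If the core is the disc $|X|\leq1$, integration gives, in $C^1$ of this disc,
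$$
\psi=\tfrac14(1-|X|^2)\big(1+\tfrac54\eps X_1\big)+{\rm const}\cdot\eps X_1+O(\te).
$$
The linear term is a uniform axial velocity, up to $O(\eps^2)$. Once it is removed, the unit circle is to first order a streamline, travelled with speed $\frac12(1+\frac\eps4X_1)$. The parametrization proportional to time is
$$
\exp\big(\ii\theta+\tfrac{\ii\eps}4\sin\theta\big)=w+\tfrac\eps8(w^2-1)+O(\eps^2).
$$
After a radial shift of size $O(\eps)$, this curve solves \eqref{st} to first order. By Lemma \ref{steady}, the true boundary is therefore
\begin{equation}\label{shape}
X=X_0+\varrho\big(w+\tfrac\eps8w^2+y\big),\qquad X_0=O(\eps),\quad\varrho=1+O(\te),\quad y=O(\te),
\end{equation}
where $X_0,\varrho$ are real constants, $y_0=y_1=0$, and $y$ is estimated in an analytic norm.

\smallskip\noindent
{\bf Step 2:} {\sl Proof of \eqref{alpha}.}
By Stokes' theorem, $\alpha\int_\T|X_\theta|^2d\theta=\int_Sr\,dX$. We evaluate both sides by \eqref{shape}, up to $o(\eps^2)$. The integral on the left is $2\pi\varrho^2(1+\eps^2/16)$. The area of the core is $\pi\varrho^2(1+\eps^2/32)$. At its centroid, $r=1+\eps X_0+\eps^2/8=\av a+\eps^2/8$. Hence $2\alpha=\av a+\eps^2/8-\eps^2/32+o(\eps^2)$.

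\smallskip\noindent
{\bf Step 3:} {\sl Proof of \eqref{omega}.}
Eigenfunctions with nonzero eigenvalue have zero mean. So only the matrix entries $\cG_{jk}$ with $jk\neq0$ matter, and kernels depending on one variable only can be discarded. We split
$$
G=-\frac A{4\pi}\log\Sigma+\Big(B-\frac A{4\pi}\log\frac q\Sigma\Big).
$$
Up to $o(\eps^2)$, $B$ is a polynomial of degree two in $X,X'$, whose quadratic part is $O(\te)$. Also
$$
\log\frac q\Sigma=2\re\log\Big(1+\frac\eps8(w+w')+\frac{y-y'}{w-w'}\Big)+2\log\varrho-\log a-\log a' .
$$
By \eqref{divided}, what remains of the bracket, up to $o(\eps^2)$, is $O(\te)$ and contains only monomials $w^iw'^k$ with $ik>0$ or $|i|=|k|=1$. Its diagonal entries with $j\geq2$ vanish. Hence it changes $\omega_j$ by $o(\eps^2)$.

Next, $A=\sqrt{aa'}(1+\frac3{16}\eps^2\Sigma)+o(\eps^2)$ and $\sqrt a=1+\frac\eps2\cos\theta+O(\eps^2)$. Using \eqref{symbol3}, and Parseval's identity for $\sqrt a$, we find for $j\geq2$
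\begin{align*}
\cG_{jj}&=\frac{\av a}{2j}+\frac{\eps^2}{16}\Big(\frac1{2(j+1)}+\frac1{2(j-1)}-\frac1j\Big)-\frac{3\eps^2}{16j(j^2-1)}+o(\eps^2)\\
&=\frac{\av a}{2j}-\frac{\eps^2}{8j(j^2-1)}+o(\eps^2).
\end{align*}
The first order part of $\cG$ only couples neighbouring modes, with
$$
\cG_{j,j+1}=\cG_{j+1,j}=\frac{\eps(2j+1)}{8j(j+1)}+o(\eps)\qquad(j\geq1).
$$
Consecutive unperturbed eigenvalues differ by $1/2$. The second order formula for a simple eigenvalue gives
\begin{align*}
\omega_j&=j\alpha-j\cG_{jj}-2j(j+1)\cG_{j,j+1}^2+2j(j-1)\cG_{j-1,j}^2+o(\eps^2)\\
&=j\alpha-\frac{\av a}2+\frac{\eps^2}{8(j^2-1)}+\frac{\eps^2}{16j(j^2-1)}+o(\eps^2).
\end{align*}
Together with \eqref{alpha}, this is \eqref{omega}.
\end{proof}

Fix $m\geq2$ and put $\eta_*:=\re(e^{-\ii\ph}\eta_m)$. The numbers attached to this mode are
\begin{equation}\label{numuA}
T=1/\omega_m,\qquad\nu=\alpha/\omega_m,\qquad\mu=\av a/(2\omega_m).
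\end{equation}
Let $M_1(\eps)$ be the derivative of \eqref{moment} at $Y_\eps$ in the direction $\eta_*n$.

\begin{lem}\label{goodA}
For almost every $\eps\in(0,\eps_0)$ the pair $(\nu,\mu)$ in \eqref{numuA} satisfies the inequalities in \eqref{cantor} for some $\gamma>0$, and
\begin{equation}\label{nonresA}
l\omega_m\neq\omega_j\quad\forall\, l,j\geq2,\qquad\frac{d\nu}{d\eps}\neq0,\qquad\av{\Theta(\ph,Y_\eps)\eta_*}\neq0,\qquad M_1\neq0 .
\end{equation}
\end{lem}

\begin{proof}
All these functions are analytic on $(0,\eps_0)$, so it suffices to examine them as $\eps\to0$. The last two tend to $1/2$ and $\pi$.

An identity $l\omega_m\equiv\omega_j$ would force $l(m-1)=j-1$, and then $ld_m=d_j$ by \eqref{omega}. This is impossible, since $j>m$ and the sequence $d_j$ is positive and decreasing. The function $\nu$ is not constant, because $d_m\neq0$.

Finally, suppose that $l\omega_m+j\alpha-\frac12\av a\equiv0$ with $j\geq1$. Then $l(m-1)+j-1=0$, so $l\leq0$. By \eqref{alpha} and \eqref{omega}, $ld_m+\frac3{64}=0$. This contradicts $d_m>\frac3{64}$. Hence Lemma \ref{ae} applies.
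\end{proof}

\subsection{The bifurcation}
We take the parameter $p=(\xi,\varpi,e)$ with $\xi=\eps$, $\varpi=(\sigma,T_0)$ and $e=\delta$. With $\alpha,c_0,a$ evaluated at $Y_{\eps,\sigma}$, we set
$$
\nu:=T_0\alpha,\qquad\mu:=\tfrac12T_0\av a,\qquad U^0(p):=(Y_{\eps,\sigma},\,T_0,\,T_0c_0,\,T_0\sigma,\,0).
$$
Then $\cF_0(U^0(p),p)=0$. To discard these steady solutions we write $U=U^0(p)+\delta V$, with $V=(W,T_V,c_V,\lambda_V,\chi_V)$, and define
\begin{align*}
\cF(V,p)&:=\Big(\int_0^1\partial_U\cF_0(U^0+t\delta V,p)[V]\,dt,\ \ \big\langle\Theta(\ph,Y_\eps)\big(\det(W,\partial_\theta Y_\eps)-\eta_*\big)\big\rangle\Big),\\
\Lambda(V,p)&:=(T_0\sigma+\delta\lambda_V,\ \chi_V).
\end{align*}
The first component of $\cF$ equals $\delta^{-1}\cF_0(U,p)$. Moreover $\partial_V\cF=\mathcal J(U,p)$, where $\ell_p$ is the linear part of the last component. If $\Lambda=0$, both counterterms of $U$ vanish.

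\begin{proof}[Proof of Theorem A]
Let $\eps_*$ be as in Lemma \ref{goodA}, with constant $2\gamma$. For $\eps$ near $\eps_*$ put $\varpi_\eps:=(0,1/\omega_m)$. Then $\cL\eta_*=0$, so $\partial_ZE[\eta_*n]$ is tangent to the curve, by \eqref{nor}. It contains only the harmonics $e^{\pm\ii\ph}$. On these harmonics $\cD$ is invertible for all $\eps$ near $\eps_*$, since $\nu(\eps_*)$ is irrational. By \eqref{tan} there is a unique odd $\zeta$ of this form with $\partial_ZE[\zeta\partial_\theta Y_\eps+\eta_*n]=0$. This gives an analytic curve $V_\eps=(W_\eps,0,0,0,0)$ of solutions of $\cF=0$, $\Lambda=0$ with $\delta=0$. We check the hypotheses of Proposition \ref{persist} at $\eps_*$.

\smallskip\noindent
{\bf (H1).} It suffices to verify (i) and (ii) of Lemma \ref{inverse} at $U^0$. Here $\beta=\partial_\theta^{-1}a/(2\alpha)=O(\eps)$, independently of $m$ and $\gamma$. This gives (i) for small $\eps_0$. For (ii), let $\mathcal J\hat U=0$. The harmonics $e^{\ii l\ph}$ of $\hat U$ decouple.

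The harmonic $l=0$, together with $\hat T,\hat c,\hat\lambda$, solves the linearization of \eqref{st} with $\hat\alpha/\alpha=-\hat T/T$. By Lemma \ref{steady} it is tangent to the family $Y_{\eps,\sigma}$, with some increment $\hat\sigma$. The constraint $N_3$ gives $\hat\sigma\,\partial_\sigma(\alpha/\av a)=0$. This derivative tends to $1$ as $\eps\to0$. Hence $\hat\sigma=0$, and this part of $\hat U$ vanishes.

For $|l|\geq2$ the normal component vanishes, by \eqref{nor} and \eqref{nonresA}. For $|l|=1$ it solves
\begin{equation}\label{one}
\cL\eta=\hat\chi\,\partial_\theta\big(\Theta(\ph,Y_\eps)\big).
\end{equation}
The function $\eta^\dagger:=T(\alpha-\cG)\partial_\ph\eta_*$ satisfies $\partial_\theta\eta^\dagger=\eta_*$ and $\partial_\ph\eta^\dagger=-T(\alpha-\cG)\eta_*$. Since $\cG$ is symmetric, $\eta^\dagger$ is orthogonal to the range of $\cL$. Thus $\hat\chi\av{\Theta\eta_*}=0$, and $\hat\chi=0$. Being even, $\eta$ is then a multiple of $\eta_*$, and $\ell_p\hat U=0$ gives $\eta=0$. Finally $\cD\zeta=0$, so $\zeta=0$.

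\smallskip\noindent
{\bf (H2).} At $\delta=\sigma=0$ the linearization of $\Lambda$ gives $\hat\sigma=\hat\chi_V=0$. We take the normal component of the linearization of $\cF$, and then the coefficient of $e^{-\ii\ph}$. The result has the form
$$
(T\cN-1)\hat\eta+\tfrac12\hat T_0\,\omega_m\eta_m=0 .
$$
Since $\omega_m=1/T$ is algebraically simple, $\hat T_0=0$.

\smallskip\noindent
{\bf (H3)} is contained in \eqref{nonresA}.

\smallskip
For $\eps\in J_{\gamma,\delta}$, Proposition \ref{persist} gives a solution of \eqref{euler} with $V=V_\eps+O(\delta)$ and $T_0=1/\omega_m+O(\delta)$. In particular $\lambda_V=O(\delta)$, so $\sigma=O(\delta^2)$. This proves the estimates of Theorem A. After shrinking $J$, we have $M[Z]=\delta M_1+O(\delta^2)\neq0$ for small $\delta>0$.

It remains to fix $\eps$ and vary $\delta$. For large $k$ let
$$
f_k(\eps):=2^k\,\big|\{\delta\in(0,2^{-k}):\eps\notin J_{\gamma,\delta}\}\big| .
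$$
By \eqref{measure} and Fubini's theorem, $\int_{J_\gamma}f_k\leq C2^{-k/5}$. These bounds are summable, so $f_k\to0$ almost everywhere in $J_\gamma$. This is the density statement. By Lemma \ref{goodA}, countably many sets $J_\gamma$, with $1/\gamma\in\mathbb N$, cover $(0,\eps_0)$ up to a null set. We conclude by taking the union of the exceptional sets over $m$.
\end{proof}

\section{{\bf Case B: cores of finite amplitude}}\label{sec:B}

\subsection{The Kelvin waves}
Let $m\geq3$. By \eqref{planar}, a Kelvin wave solves
\begin{equation}\label{kw}
(\alpha-\cG)K_\theta=-\ii\Omega K,\qquad\text{that is}\qquad\big(\alpha D+\Omega-\tfrac12\sgn D\big)K=\cR_KDK .
\end{equation}
Dilations of $K$ change neither this equation nor the operator $D\cG$. We may therefore normalize the area afterwards. The existence of the branch is known \cite{Bu}, \cite{HMV}. We need its expansion in the present parametrization.

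\begin{lem}\label{kelvin}
For small $\delta$ there is an analytic branch of solutions of \eqref{kw} with
$$
K=w+\delta w^{1-m}+O(\delta^3),
$$
$$
\alpha=\frac1{2m}-\frac{m-1}4\delta^2+O(\delta^3),\qquad\Omega=\frac{m-1}{2m}-\frac{m-1}4\delta^2+O(\delta^3).
$$
\end{lem}

\begin{proof}
Put $K=w+\delta y$ and $\Omega=\frac12-\alpha+\delta\varsigma$, where $y$ has real coefficients supported in $1+m\Z$, with $y_1=0$ and $y_{1-m}=1$. Divide \eqref{kw} by $\delta$. By \eqref{linR}, at $\delta=0$ the equations are $\varsigma=0$ and
$$
km\alpha\,y_{1+km}=0,\qquad\big(\tfrac12-km\alpha\big)y_{1-km}+\tfrac12y_{1+km}=0\qquad(k\geq1).
$$
They are solved by $y=w^{1-m}$, $\alpha=1/(2m)$. The derivative with respect to $(y,\alpha,\varsigma)$ is a triangular isomorphism from $X_{\rho,1}\times\R^2$ to $X_{\rho,0}$. The analytic Implicit Function Theorem gives the branch.

For $K^0:=w+\delta w^{1-m}$, formula \eqref{divided} shows that $\cR_{K^0}$ has the kernel
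\begin{equation}\label{Rk}
\frac1{2\pi}\re\sum_{k\geq1}\frac{\delta^kh^k}k,\qquad h:=\sum_{i=1}^{m-1}w^{i-m}w'^{-i}.
\end{equation}
Therefore
$$
\cR_{K^0}DK^0=\frac\delta2w^{1-m}-\frac{m-1}2\delta^2w-\frac{(m-1)(m-2)}4\delta^3w^{m+1}+O(\delta^4).
$$
Take $K=K^0-\frac12(m-1)(m-2)\delta^3w^{m+1}$, and let $\alpha,\Omega$ be the quadratic polynomials in the statement. Comparing the coefficients of $w$, $w^{1-m}$, $w^{1+m}$, and using \eqref{linR}, we see that \eqref{kw} holds up to $O(\delta^4)$. This proves the expansions.
\end{proof}

For $k\in\Z$ consider the operator
$$
\cN_k:=k\Omega+D(\alpha-\cG)
$$
at $K_\delta$, acting on functions with Fourier support in $k+m\Z$. For $k=0$ we restrict it to even functions of zero mean, with values in odd functions. Differentiating \eqref{kw} gives $\cN_1K_\theta=0$.

\begin{lem}\label{kerB}
For all $\delta\in I$ outside a countable set, $\cN_k$ is injective for every $k\neq\pm1$, and $\ker\cN_1=\mathbb CK_\theta$.
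\end{lem}

\begin{proof}
By complex conjugation it suffices to take $k=-n\leq0$. Each $\cN_{-n}:H^1\to L^2$ is an analytic family of Fredholm operators, because $\alpha>0$. The dimension of its kernel takes its minimum value outside a discrete subset of $I$. So we only need to prove the claim for fixed $n$ and small $\delta\neq0$.

At $\delta=0$ the symbol of $2m\,\cN_{-n}$ is $j-m\sgn j-n(m-1)$. Put $j_n:=m+n(m-1)$. The kernel is spanned by $\cos m\theta$ if $n=0$, by $w^{j_1}$ and $w^{-1}$ if $n=1$, and by $w^{j_n}$ if $n\geq2$.

Suppose that the claim fails along a sequence $\delta\to0$. Choose $\eta\in\ker\cN_{-n}$ of unit $L^2$ norm, orthogonal to $\overline{K_\theta}$ if $n=1$. These functions are bounded in $H^1$. A subsequence converges in $L^2$ to a nonzero multiple of $w^{j_n}$, or of $\cos m\theta$ if $n=0$.

In \eqref{Rk}, the powers of $1/w'$ are at most $m-1$ in $h$, and at most $2m-2$ in $h^2$. The coefficient of $(ww')^{-m}$ in $h^2$ is $m-1$. Since $j_n\geq2m-1$ for $n\geq1$,
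$$
\cR_Kw^{j_n}=O(\delta^3)\quad(n\geq1),\qquad\cR_K\cos m\theta=\tfrac{m-1}4\delta^2\cos m\theta+O(\delta^3).
$$
We pair $\cN_{-n}\eta=0$ with $w^{-j_n}$, or with $\sin m\theta$ if $n=0$. By Lemma \ref{kelvin} and the symmetry of $\cR_K$,
$$
(j_n-n)\,\delta^2\av{\eta\,w^{-j_n}}=O(\delta^3)\quad(n\geq1),\qquad\delta^2\av{\eta\cos m\theta}=O(\delta^3)\quad(n=0).
$$
As $j_n>n$, both alternatives are contradictory.
\end{proof}

The numbers attached to $Z_\delta$ are
\begin{equation}\label{numuB}
T=\frac1{m\Omega},\qquad\nu=\frac{\alpha+\Omega}{m\Omega},\qquad\mu=\frac1{2m\Omega}.
\end{equation}

\begin{lem}\label{goodB}
For almost every $\delta\in I$ the conclusion of Lemma \ref{kerB} holds, the pair $(\nu,\mu)$ in \eqref{numuB} satisfies the inequalities in \eqref{cantor} for some $\gamma>0$, and $\partial_\delta\alpha$, $\partial_\delta\Omega$, $\partial_\delta\nu$, $M[Z_\delta]$ are all nonzero.
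\end{lem}

\begin{proof}
By Lemma \ref{kelvin}, $\alpha$ and $\Omega$ are not constant. They have the same quadratic term, and $\alpha(0)<\Omega(0)$ because $m\geq3$. So $\nu$ is not constant. Also $M[Z_\delta]=\pi\delta+O(\delta^2)$. Finally,
$$
m\Omega\,(l+\nu j-\mu)=(lm+j)\Omega+j\alpha-\tfrac12 .
$$
If this vanishes identically, its quadratic term gives $lm+j=-j$. Its constant term is then $j(\alpha(0)-\Omega(0))-\frac12<0$, a contradiction. We conclude by analyticity and Lemma \ref{ae}.
\end{proof}

\subsection{Bending the core}
We now take $\xi=\delta$, $\varpi=\mu$, $e=(\eps,\te)$ and
$$
\nu:=\frac1m+2\mu\alpha(\delta),\qquad\cF:=(\cF_0,\chi),\qquad\Lambda:=\lambda .
$$
By \eqref{kw}, for $e=0$ the equation $\cF=0$ has the solutions
\begin{equation}\label{family}
U^0(\delta,\mu):=\Big(Z_\delta,\ 2\mu,\ 0,\ \frac1m-2\mu\Omega(\delta),\ 0\Big).
\end{equation}
They satisfy $\Lambda=0$ along the curve \eqref{numuB}.

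\begin{proof}[Proof of Theorem B]
Let $\delta_*$ be as in Lemma \ref{goodB}, with constant $2\gamma$. We check the hypotheses of Proposition \ref{persist}.

\smallskip\noindent
{\bf (H1).} Here $a\equiv1$, so $\Phi=1$. Let $\mathcal J\hat U=0$. Differentiating \eqref{family} at fixed $\mu$ gives
$$
\mathcal J\,\partial_\delta U^0=(-T\partial_\delta\alpha\,Z_\theta,\ 0).
$$
Since $\partial_\delta\Omega\neq0$, there is $t\in\R$ such that $\hat U-t\,\partial_\delta U^0$ has no $\lambda$-component. Write it as $(\zeta Z_\theta+\eta n,\hat T,\hat c,0,\hat\chi)$. The constraints give $\hat T=\hat\chi=0$ and $\av\eta=\av{Z_1\eta}=0$. By \eqref{nor}, $\cL\eta=-\hat c\,\partial_\theta Z_1$.

Expand $\eta=\sum_ke^{\ii k\ph/m}\eta^{(k)}(\theta-\ph/m)$. Each $\eta^{(k)}$ has Fourier support in $k+m\Z$, and $\cL$ acts on it as $\ii T\cN_k$. The function $\eta^{(0)}$ is even and has zero mean. By Lemma \ref{kerB}, $\eta^{(k)}=0$ for $k\neq\pm1$. For $k=1$,
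$$
\ii T\cN_1\eta^{(1)}=-\tfrac12\hat c\,K_\theta .
$$
By \eqref{kw} and the symmetry of $\cG$, we have $\av{\overline K\,\cN_1f}=0$ for all $f$. On the other hand $\av{\overline KK_\theta}=\ii$. Thus $\hat c=0$ and $\eta^{(1)}\in\mathbb CK_\theta$. Being real and even, $\eta$ is a multiple of $\partial_\theta Z_2$. Since $\av{Z_1\partial_\theta Z_2}=1/2$, it vanishes.

Now \eqref{tan} gives $\cD\zeta=tT\partial_\delta\alpha$. Taking the mean we get $t=0$, and then $\zeta=0$. So $\hat U=0$, and Lemma \ref{inverse} applies.

\smallskip\noindent
{\bf (H2).} Since $\mathcal J$ is injective, an element of the kernel has $\hat U=\hat\mu\,\partial_\mu U^0$. Hence $0=\hat\lambda=-2\Omega\hat\mu$.

\smallskip\noindent
{\bf (H3)} is contained in Lemma \ref{goodB}.

\smallskip
Choose $\gamma>0$ and a compact set $\mathcal K\subset I_0$ of such points $\delta_*$, with $|I_0\setminus\mathcal K|<\varkappa/2$. Cover $\mathcal K$ by finitely many of the intervals $J$ of Proposition \ref{persist}. Take $e=(\eps,\eps^2\log(1/\eps))$, and let $\mathcal A_\eps$ be the union of the sets $\mathcal K\cap J_{\gamma,e}$. By \eqref{measure}, $|\mathcal K\setminus\mathcal A_\eps|\leq C\eps^{1/5}<\varkappa/2$ for small $\eps$.

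For $\delta\in\mathcal A_\eps$ we obtain a solution of \eqref{euler}. The estimates follow from \eqref{close} and \eqref{speed}, since $c=O(\eps)$. Finally, $M[Z_\delta]$ is bounded away from zero on $\mathcal K$, so $M[Z]\neq0$ for small $\eps$.
\end{proof}

\section{Appendix}

\noindent{\sl Proof of Lemma \ref{analytic}.}
We use three facts, all uniform for small $\rho$.

(a) Composition with a real analytic function is a bounded analytic map on a small ball of $X_{\rho,s}$ around an analytic argument. This follows from Taylor's series, Cauchy's estimates and the algebra property.

(b) If $f\in X_{\rho,s}(\T^3)$ vanishes for $\theta=\theta'$, then $f/(w-w')\in X_{\rho,s-1}$, with norm at most $C\|f\|_{\rho,s}$. Indeed $f=\sum\hat f_{ljk}e^{\ii l\ph}w^j(w'^k-w^k)$, and we apply \eqref{divided}.

(c) The maps $f\mapsto\int f\,d\theta'$ and $f\mapsto\int f\log\Sigma\,d\theta'$ are bounded from $X_{\rho,s}(\T^3)$ to $X_{\rho,s}(\T^2)$.

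Write $q(x,x')=(x'-x)\cdot{\sf M}(x,x')(x'-x)$, where the matrix ${\sf M}$ is analytic and positive definite. Let $y:=Z'-Z$. Since $\Sigma=-(w-w')^2/(ww')$, fact (b) applied to each factor gives $y_iy_k/\Sigma\in X_{\rho,s-1}$. For $Z=Z_*$ the function $y\cdot{\sf M}y/\Sigma$ is positive on $\T^3$, because the curves are embedded. By (a),
$$
B_0:=B-\frac A{4\pi}\log\frac q\Sigma
$$
has the required properties. The kernel $A(Z,Z')$ is symmetric and equals $a$ on the diagonal. So $A-\frac12(a+a')$ vanishes there to second order, and two applications of (b) give $A_0$.

To treat $u$ we turn the area integral into a contour integral. The field $y\int_0^1f(x+ty)\,t\,dt$ has divergence $f(x+y)$ with respect to $y$. For $f=\nabla_xG(x,\cdot)$ it is bounded near $y=0$. Hence
$$
\nabla\psi(\ph,Z)=\int_\T\int_0^1t\,\nabla_xG(Z,Z+ty)\det(y,Z_\theta')\,dt\,d\theta' .
$$
With all coefficients evaluated at $(Z,Z+ty)$,
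$$
t\nabla_xG=t\nabla_xB-\frac{t\nabla_xA}{4\pi}\log(t^2\,y\cdot{\sf M}y)-\frac A{4\pi}\,\frac{t\,y\cdot(\nabla_x{\sf M})y-2{\sf M}y}{y\cdot{\sf M}y}.
$$
After multiplication by $\det(y,Z'_\theta)$, the last numerator is at least quadratic in $y$. So the integrand is a combination of $1$, $\log t$ and $\log\Sigma$, whose coefficients are analytic functions of $t$, $Z$, $Z'$, $Z'_\theta$, $y_iy_k/\Sigma$ and the parameters. Facts (a) and (c) finish the proof. \qed

\bigskip
\noindent{\sl Proof of Lemma \ref{ae}.}
Let $\nu,\mu$ be $C^1$ functions on a compact interval, with $|d\nu/d\xi|\geq c_1>0$. For large $j$, the functions $\nu j$ and $\nu j-\mu$ have derivative at least $c_1j/2$ in absolute value. Only $O(j)$ values of $l$ can violate \eqref{cantor}, and each does so on a set of measure $O(j^{-5/2})$. Thus, for large $j_0$,
\begin{equation}\label{tail}
\big|\{\xi:\ \text{an inequality in \eqref{cantor} with }j>j_0\text{ fails}\}\big|\leq Cj_0^{-1/2}.
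\end{equation}
In the analytic case such intervals exhaust the domain, up to a discrete set. So almost every point violates only finitely many of the inequalities with $\gamma=1$. Outside a countable set no divisor vanishes, and it suffices to decrease $\gamma$. \qed

\bigskip
\noindent{\sl Proof of Proposition \ref{persist}.}
Write $(U_*,p_*)$ for the point $\xi=\xi_*$ of the curve. Let $\cP$ be the intersection of $\cP_\gamma$ with a small closed ball around $p_*$. It is compact.

\smallskip\noindent
{\bf Step 1:} {\sl Newton's iteration.}
For $p\in\cP$ define
$$
U_0:=U_*,\qquad U_{k+1}:=U_k-\cS(U_k,p)\,\cF(U_k,p).
$$
Let $\rho_k:=\frac12\rho_0(1+2^{-k})$ and $r_k:=\|\cF(U_k,p)\|_{\rho_k,0}$. We apply \eqref{approx} with $\rho=\frac12(\rho_k+\rho_{k+1})$, and use twice the inequality $\|f\|_{\rho-t,s}\leq C_st^{-s}\|f\|_{\rho,0}$. As long as the iterates satisfy \eqref{ball}, Taylor's formula gives
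$$
\|U_{k+1}-U_k\|_{\rho_{k+1},20}\leq C_1^{k+1}r_k,\qquad r_{k+1}\leq C_1^{k+1}r_k^2 .
$$
Hence $C_1^{k+2}r_k\leq(C_1^2r_0)^{2^k}$, where $r_0\leq C|p-p_*|$. If the ball is small, the iterates remain in \eqref{ball}. They converge to a zero $U(p)$ with $\|U(p)-U_*\|_{\rho_0/2,20}\leq C|p-p_*|$.

\smallskip\noindent
{\bf Step 2:} {\sl Dependence on the parameters.}
Fix $\rho:=\rho_0/4$ and $p\in\cP$. Let $(U(p)+\Delta U,\,p+\Delta p)$ be any zero of $\cF$ which is close to $(U_*,p_*)$ in $X_{\rho_0/2,20}$. We expand $\cF$ at $(U(p),p)$ and apply the left inverse $\cS$. This gives
$$
\|\Delta U+\cS\,\partial_p\cF[\Delta p]\|_{\rho,0}\leq C\big(\|\Delta U\|_{\rho,20}^2+|\Delta p|^2\big).
$$
By H\"older's inequality,
$$
\|\Delta U\|_{\rho,20}^2\leq\|\Delta U\|_{\rho,0}^{3/2}\|\Delta U\|_{\rho,80}^{1/2}\leq C\|\Delta U\|_{\rho,0}^{3/2}.
$$
Since $\Delta U$ is small, we deduce
\begin{equation}\label{whitney}
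\|\Delta U\|_{\rho,0}\leq C|\Delta p|,\qquad\|\Delta U+\cS\,\partial_p\cF[\Delta p]\|_{\rho,0}\leq C|\Delta p|^{3/2}.
\end{equation}
In particular $U(p)$ is continuous with values in $X_{\rho,20}$, and so $\cS\,\partial_p\cF$ is continuous on $\cP$. Also $U(p_\xi)=U_\xi$ whenever $p_\xi\in\cP$ and $\xi$ is near $\xi_*$.By \eqref{whitney} and Whitney's extension theorem \cite{Wh}, the function $\Lambda(U(p),p)$ extends to a $C^1$ function $\tilde\Lambda$, whose differential on $\cP$ is $\partial_p\Lambda-\partial_U\Lambda\,\cS\,\partial_p\cF$.

\smallskip\noindent
{\bf Step 3:} {\sl The equation $\Lambda=0$.}
By (H2), $\partial_\varpi\tilde\Lambda(p_*)$ is invertible. Hence, near $p_*$, the zero set of $\tilde\Lambda$ is the graph of a $C^1$ function $\varpi(\xi,e)$. By Step 2, $\varpi(\xi,0)=\varpi_\xi$ for $\xi\in J_\gamma$.

The tangent vector to the curve $(U_\xi,p_\xi)$ solves the linearized system. Since $\cS$ is a left inverse, $\partial_\xi\varpi(\xi_*,0)$ equals the derivative of $\varpi_\xi$ at $\xi_*$. Let $\nu(\xi,e),\mu(\xi,e)$ be the values of $\nu,\mu$ on the graph. By (H3), $|\partial_\xi\nu(\xi,e)|\geq c_1>0$ for $J$ and $e$ small.

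We define
$$
J_{\gamma,e}:=\{\xi\in J_\gamma:\ (\xi,\varpi(\xi,e),e)\in\cP\}.
$$
On this set $U(p)$ solves $\cF=0$, $\Lambda=0$, and \eqref{close} follows from \eqref{whitney}. For $\xi\in J_\gamma$, the divisors change by at most $Cj|e|$ between $0$ and $e$. So the inequalities in \eqref{cantor} hold for $j\leq j_0:=(\gamma/C|e|)^{2/5}$. Estimate \eqref{tail} now gives \eqref{measure}. \qed

\end{document}
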